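\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}
\def\calo{\mathcal{O}}\def\T{\mathbf{T}}\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}\def\q{\mathfrak{q}}
\def\cA{\mathcal{A}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}\def\cT{\mathcal{T}}
\def\GL{\mathrm{GL}}\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}}\def\Frob{\mathrm{Frob}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Gal{\mathrm{Gal}}\def\Sel{\mathrm{Sel}}
\def\tr{\mathrm{tr}\,}\def\len{\mathrm{len}}\def\Lalg{L^{\mathrm{alg}}}\def\rb{\bar\rho}

\title[Adjoint $L$-values and congruence ideals]{Adjoint $L$-values and congruence ideals for $\GL(n)$ over a CM field}
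\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{\bf Introduction}

A prime is a congruence prime for a cusp form if, modulo that prime, the form has the same Hecke eigenvalues as another one of the same weight and level. For elliptic modular forms these primes can be read off from one $L$-value. Away from an exceptional set, Hida \cite{H1} showed that each prime factor of the algebraic part of the adjoint $L$-value at $s=1$ is a congruence prime, and Hida \cite{H2} and Ribet \cite{R2} showed that each congruence prime is such a factor. For Hilbert modular forms with large residual image see Dimitrov \cite{Dm}. Balasubramanyam and Raghuram \cite{BR} extended the first implication to $\GL_n$ over any number field, and left the converse open.

Fong \cite{Fo} has since shown that, in the absence of boundary torsion, their $L$-value generates the congruence ideal of the integral cohomology. This ideal might be larger than the congruence ideal of the Hecke algebra. The two agree if top-degree cohomology is free over the Hecke algebra. The method of Calegari and Geraghty \cite{CG} yields such freeness (see also Tilouine--Urban \cite{TU}) on the assumption of two conjectures: vanishing of mod $p$ cohomology outside the cuspidal range, and local--global compatibility for torsion classes. For the first when $n=2$ see Gholami \cite{Gh}. The second is proved in \cite{ACC, CN} modulo a nilpotent ideal, for CM fields with sufficiently many places above $p$; for characteristic zero see \cite{AHTW}. In this article we prove the converse for every $n$, for the CM fields and primes specified below, without assuming either conjecture. We also determine the exact power of the prime in the $L$-value.

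\medskip

Let $n\ge2$. Let $F$ be a CM field containing an imaginary quadratic field $F_0$, with maximal totally real subfield $F^+$ and complex conjugation $c$. Put
$$f=[F^+:\Q],\qquad d=n^2f,\qquad b=\tfrac12n(n-1)f,\qquad t=b+nf-1,$$
so that $[b,t]$ is the cuspidal range. Let $\pi$ be a cohomological cuspidal representation of $\GL_n(\A_F)$ of weight $\lambda=(\lambda_{\tau,i})$ and conductor $\n$. Put
$$h_{\tau,i}=\lambda_{\tau,i}+n-i,\qquad H=1+\max_\tau\,(h_{\tau,1}-h_{\tau,n}).$$
We assume \emph{one} of the following conditions.
\begin{itemize}
\item[(W1)] $\lambda$ is regular and $f\ge n$.
\item[(W2)] $f\geq2$, and for each $\tau$ the numbers $0$ and $h_{\tau,i}-h_{\tau,j}$ $(i<j)$ are at mutual distance $\geq2$.
\item[(W3)] $\lambda$ is arbitrary, $f>n^2$, and $2n$ divides $(n-1)f$.
\end{itemize}
Fix a prime $p$, an isomorphism $\overline\Q_p\simeq\C$, and a large finite extension $E/\Q_p$, with integers $\calo$, maximal ideal $\wp$ and residue field $\kappa$. Let $\rho_\pi$ be the Galois representation of $\pi$ \cite{HLTT, Sc, Va}, and $\rb$ its reduction. We assume \emph{all} of the following.
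\begin{itemize}
\item[(H1)] $p>2nH$, and $p$ is prime to $\n$, unramified in $F$ and split in $F_0$.
\item[(H2)] $\rb$ is decomposed generic, $\rb(G_{F(\mu_p)})$ is enormous, and $\rb(\sigma)$ is scalar for some $\sigma\in G_F\smallsetminus G_{F(\mu_p)}$.
\item[(H3)] Either $\rb\otimes\rb^c$ is absolutely irreducible; or $\lambda$ is regular, $\pi$ is the twist of a conjugate self-dual representation by an algebraic Hecke character, and $\ad^0\rb$ is absolutely irreducible.
\item[(H4)] $H^2(F_v,\ad\,\rb)=0$ at the places $v$ dividing $\mathrm{N}\n\cdot\mathrm{disc}(F)$.
\end{itemize}
The conditions (H2) are those of \cite[Thm.\,6.1.1]{ACC}. Decomposed generic means that there is a prime $p'\ne p$, completely split in $F$, above which $\rb$ is unramified with Frobenius eigenvalues satisfying $\alpha_i/\alpha_j\neq p'$ for $i\ne j$.

Let $\pi'$ run over the cuspidal representations of weight $\lambda$ and conductor dividing $\n$. Let $m(\pi,\pi')$ be the largest $m$ for which the eigenvalues on $\pi$ and $\pi'$ of all the Hecke operators $T_{v,i}$, $v\nmid p\n$, agree modulo $\wp^m$. Let $\T$ be the $\calo$-algebra generated by these operators on the $\pi'$ with $m(\pi,\pi')>0$, including $\pi$. If $\phi_\pi:\T\to\calo$ is the character given by $\pi$, the \emph{congruence ideal} is $\eta_\pi=\phi_\pi(\mathrm{Ann}_\T\ker\phi_\pi)$. Finally, let
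$$\Lalg(1,\Ad^0,\pi)=\frac{L(1,\Ad^0,\pi)}{\omega_F\cdot\mathfrak p_{\rm ram}(\pi)\cdot\mathfrak p_\infty(\pi)\cdot\mathfrak p(\pi)\cdot\mathfrak q(\tilde\pi)}\in\calo$$
be the value defined in \cite{BR}, with the integrally normalized periods of that paper. No sign character occurs, since $F$ has no real place.

\begin{thm}\label{thm:main}
Under these hypotheses, $\Lalg(1,\Ad^0,\pi)$ generates $\eta_\pi$, and
$$\max_{\pi'\not\simeq\pi}m(\pi,\pi')\ \le\ v_\wp\bigl(\Lalg(1,\Ad^0,\pi)\bigr)\ \le\ \sum_{\pi'\not\simeq\pi}m(\pi,\pi').$$
In particular, $\wp$ divides $\Lalg(1,\Ad^0,\pi)$ if and only if $\pi$ is congruent modulo $\wp$ to a cuspidal $\pi'\not\simeq\pi$ of weight $\lambda$ and conductor dividing $\n$.
\end{thm}

This is deduced in \S\ref{sec:main} from the following statement, proved in \S\ref{sec:patch}. Here $\m$ is the maximal ideal of the Hecke algebra attached to $\pi$.

\begin{thm}\label{thm:free}
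Under the same hypotheses, the torsion-free quotient of $H^t(X_{K_1(\n)},V_\lambda)_\m$ is free of rank one over $\T$.
\end{thm}

We start from the degree shifting of \cite{ACC}, which places the cohomology of $\GL_n$ in the boundary of a Shimura variety for $\mathrm U(n,n)$, and from the vanishing theorem of Caraiani and Scholze \cite{CS}. The main observation (Prop.\,\ref{prop:key}) is that a Hecke operator which kills the cusp forms on $\mathrm U(n,n)$ kills, up to homotopy, one differential of the cochain complex of $\GL_n$. We use it twice. First, Ribet's method \cite{R1, Wi, BC1} bounds the Eisenstein congruences on $\mathrm U(n,n)$ by an Asai Selmer group, which we make small by twisting at auxiliary primes in the spirit of Mazur and Rubin \cite{MR}. This shows that the part of the complex in the cuspidal range is a direct summand. Second, after patching that summand as in \cite{CG}, the observation bounds the number of generators of its Hecke algebra. Freeness then follows by Diamond's argument \cite{Di}.

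One would like the converse for every number field and every weight, and we do not obtain this. The conditions (W1)--(W3) serve only to provide enough Kostant degrees (Lemma \ref{lem:len}); they exclude imaginary quadratic fields. Condition (H4) excludes, for instance, primes of level lowering.

\section{\bf Automorphic cohomology and the adjoint $L$-value}

\subsection{The basic set-up}\label{sec:setup}
We follow the conventions of \cite{ACC}: Frobenius elements are geometric and correspond to uniformizers, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We replace $E$ by finite unramified extensions whenever convenient; this affects none of our assertions.

Let $\Sigma_0$ be the set of primes dividing $p\cdot\mathrm N\n\cdot\mathrm{disc}(F)$. Call a place of $F$ \emph{good} if its residue characteristic splits in $F_0$, lies outside $\Sigma_0$, and is not involved in the level or coefficients under discussion. Good places have density one. By Chebotarev's theorem the $T_{v,i}$ at good places generate $\T$, and, by \cite{Sc}, they determine a mod $p$ system of eigenvalues. Unramified Hecke operators will always be taken at good places. We write $q_v$ for the norm of $v$, and $P_v(X)=\sum_i(-1)^iq_v^{i(i-1)/2}T_{v,i}X^{n-i}$.

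The space $X_K=\GL_n(F)\backslash\GL_n(\A_F)/\mathrm U(n)^f\R_{>0}K$ has dimension $d-1=b+t$. Let $V_\lambda$ be the lattice of highest weight $\lambda$, which is unique up to scaling by (H1). Also by (H1), finite subgroups of $\GL_{2n}(F)$ have order prime to $p$. Hence our cohomology complexes are perfect and satisfy Poincar\'e duality even at non-neat level. Vanishing theorems quoted for neat level and constant coefficients apply to them by the Hochschild--Serre spectral sequence. We represent perfect complexes over local rings by minimal complexes of finite free modules, and $\End$ of a complex means endomorphisms up to homotopy.

Put $C=R\Gamma(X_{K_1(\n)},V_\lambda)_\m$, where $K_1(\n)$ is the group which fixes the line of new vectors of $\pi$. As $\rb$ is absolutely irreducible and decomposed generic, the following are known.
\begin{itemize}
\item[(a)] At any level, cohomology with and without compact supports agree after localization at $\m$ \cite[Thm.\,4.2]{NT}.
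\item[(b)] $H^*(C)[1/p]$ is cuspidal \cite[Thm.\,2.4.10]{ACC}. Thus the Hecke algebra of $H^t(C)[1/p]$ is $\T$, and the $\pi$-isotypic parts in degrees $b$ and $t$ are lines.
\item[(c)] $\rho_\pi$ is crystalline above $p$, with $\tau$-weights $h_{\tau,1},\dots,h_{\tau,n}$ \cite[Thm.\,4.3.1]{CN}.
\end{itemize}

\subsection{The cohomological pairing}
Let $L$ be the torsion-free quotient of $H^b(C)$. Let $\tilde L$ be the corresponding lattice in degree $t$ for the contragredient $\tilde\pi$. Let $e_\pi$ and $e_{\tilde\pi}$ be the projectors onto the isotypic lines, and let $\vartheta$ and $\tilde\vartheta$ generate $L\cap e_\pi L$ and $\tilde L\cap e_{\tilde\pi}\tilde L$. All we need about the $L$-value and its normalization is the formula
$$\Lalg(1,\Ad^0,\pi)=\langle\vartheta,\tilde\vartheta\rangle$$
of \cite[\S3.3]{BR}, valid up to $\calo^\times$, where the bracket is the Poincar\'e pairing. By (a) this pairing is perfect on $L\times\tilde L$. The dual of the saturated line $\calo\vartheta$ is therefore $e_{\tilde\pi}\tilde L$, and so, as in \cite{BR, Fo},
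\begin{equation}\label{eq:pair}
\calo/\bigl(\Lalg(1,\Ad^0,\pi)\bigr)\ \simeq\ e_{\tilde\pi}\tilde L/(\tilde L\cap e_{\tilde\pi}\tilde L).
\end{equation}

\subsection{Auxiliary levels}
Let $N\ge1$. Let $Q$ be a finite, possibly empty, set of good places of degree one with distinct residue characteristics. For $v\in Q$ suppose that $q_v\equiv1\pmod{p^N}$ and that $\rb(\Frob_v)$ has distinct eigenvalues, and mark one of them, $\alpha_v$. Let $K\subset K_1(\n)$ be the subgroup whose last row is $(0,\dots,0,*)$ modulo each $v\in Q$. The entries $*$ give a surjection $\delta:K\to\Delta=(\Z/p^N)^Q$. Put $A=(\calo/\wp^N)[\Delta]$, with $K$ acting through $\delta$.

For $v\in Q$, the double cosets of $\mathrm{diag}(\varpi_v1_i,1_{n-i})$ give commuting operators $U_{v,i}$ on $R\Gamma(X_K,V_\lambda\otimes A)_\m$. Let $C_Q$ be the summand on which, residually, $U_{v,n}$ is $\det\rb(\Frob_v)$ and $U_{v,i}$ $(i<n)$ is the $i$-th elementary symmetric function of the unmarked eigenvalues. Then $U_v=U_{v,n-1}U_{v,n}^{-1}$ is residually $\alpha_v^{-1}$. Let $\T_Q\subset\End_A(C_Q)$ be the $\calo$-algebra generated by the $T_{v,i}$, and let $\T_Q^+=\T_Q[U_v:v\in Q]$. These are finite local rings.

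\begin{lemma}\label{lem:aux}
\begin{enumerate}
\item $C_Q\otimes_A\calo/\wp^N\simeq C\otimes\calo/\wp^N$, compatibly with the $T_{v,i}$.
\item $\T_Q$ contains the image of $A$.
\item If $u\equiv1\pmod\n$ is a totally positive unit of $F^+$, then $\delta(u)=1$ in $\T_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is standard; compare \cite[\S5]{KT}. The map is pull-back followed by projection, and we may check that it is an isomorphism modulo $\wp$. The Iwahori--Hecke algebra at $v$ is then $\kappa[\Z^n\rtimes S_n]$. Localize the cohomology at Iwahori level at the central character given by the eigenvalues of $\rb(\Frob_v)$. The result is the sum of $n!$ generalized $\Z^n$-eigenspaces, permuted simply transitively by $S_n$. Our map goes from its $S_n$-invariants to the $S_{n-1}$-invariants in the sum of those eigenspaces whose last coordinate is $\alpha_v$. Both project isomorphically onto any one of these eigenspaces.

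(2), (3) The centre of $\GL_n(F\otimes\R)$ is connected. So a scalar in $F^\times$ which is a unit at $p$ acts on $C_Q$, up to homotopy, by the central character of $V_\lambda$. By purity of $\lambda$ this character is trivial on the units in (3), which also act by $\delta(u)^{-1}$. This proves (3). It also shows that the id\`eles prime to $p$ act through the ray class group modulo $p^N\n Q$. This action contains that of $\Delta$, and each ray class acts as some $T_{v,n}$ with $v$ good.
\end{proof}

\subsection{Shifts of the weight}
By purity \cite[Lemme 4.9]{Cl}, $h_{\tau,i}+h_{\tau c,n+1-i}$ is a constant $\mathsf w$. A \emph{shift} is a family $k=(k_\tau)$ of integers with $k_\tau=k_{\tau c}$, $|k_\tau|\le H$, and $k_\tau\ne h_{\tau,i}-h_{\tau,j}$ for all $i,j$. Let $\Phi$ be the set of the $f$ embeddings $\tau$ extending a fixed embedding of $F_0$, and put
$$\len(k)=\sum_{\tau\in\Phi}\#\{(i,j):h_{\tau,i}-h_{\tau,j}>k_\tau\}.$$
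Let $\cL$ be the set of these lengths. Note that $\len(-k)=d-\len(k)$.

\begin{lemma}\label{lem:len}
We have $b\in\cL$. For each integer $i\in[b,t]$ there is $j\in\cL$ with $j\le i\le j+f-2$.
\end{lemma}

\begin{proof}
The values $k_\tau=H$ and $-H$ contribute $0$ and $n^2$. So $\cL$ contains all multiples of $n^2$ in $[0,d]$, which suffices under (W3).

Under (W2), the shifts with $s$ negative entries in $\Phi$ give all lengths from $sn(n+1)/2$ to $sn(n+1)/2+b$. As $b+1\ge n(n+1)/2$, we get $\cL=\{0,\dots,d\}$.

Under (W1), the values $k_\tau=\pm1$ contribute $n(n\mp1)/2$, so $b+ns\in\cL$ for $0\le s\le f$. The values $\pm(h_{\tau,1}-h_{\tau,n}-1)$ contribute $1$ and $n^2-1$. Hence a pair of entries $1,-1$, of total contribution $n^2$, can be replaced by a pair contributing $n^2\pm1$. So $b+ns\pm1\in\cL$ for $0<s<f$. Consecutive elements of $\cL\cap[b,t+1]$ thus differ by at most $n-1\le f-1$.
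\end{proof}

\section{\bf Boundary cohomology and cusp forms on $\mathrm U(n,n)$}

\subsection{Some homological algebra}
Let $D$ be a bounded complex of finite free modules over a noetherian local ring. Let $J_j(D)\subset\End(D)$ be the set of classes of chain maps $\theta$ such that $\theta\partial$ vanishes on $D^{j-1}$. Equivalently, $\theta=\theta^-+\theta^+$, where $\theta^-$ and $\theta^+$ are chain maps which vanish in degrees $\ge j$ and $<j$ respectively. This property survives base change, and composition on either side with chain maps to or from another complex. In particular, $J_j(D)$ is a two-sided ideal which depends only on the homotopy type of $D$.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item If $D$ is minimal and $1\in J_j(D)$, then $\partial$ vanishes on $D^{j-1}$.
\item Suppose that the ring is regular and $H^*(D)$ is supported on a closed set $Z$ of codimension $\gamma$. Then $J_j(D)$ kills $H^i(D)$ for $j\le i<j+\gamma$.
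\end{enumerate}
\end{lemma}

\begin{proof}
(1) A chain map homotopic to the identity of a minimal complex is invertible.

(2) In degrees $\ge j$ the map $\theta$ agrees with $\theta^+$, which factors through the subcomplex $D^{\ge j}$. As $R\Gamma_ZD=D$, it factors in the derived category through $R\Gamma_Z(D^{\ge j})$. Local cohomology of a free module along $Z$ vanishes below degree $\gamma$, so the last complex is exact below degree $j+\gamma$.
\end{proof}

\subsection{Twisting characters}\label{sec:twist}
Fix $N$, $Q$, a shift $k$, and integers $a_\tau$ with $a_\tau+a_{\tau c}=2n-1-\mathsf w-k_\tau$. Let $\Lambda=(\calo/\wp^N)[Y]/(Y^e)$. We use characters $\chi=\chi_0\,\xi\,\chi_1:G_F\to\Lambda^\times$ of the following kind.
\begin{itemize}
\item $\chi_0$ has values in $(\calo/\wp^N)^\times$, corresponds to $x\mapsto\prod_\tau\tau(x)^{-a_\tau}$ on $(\calo_F\otimes\Z_p)^\times$, and is unramified above the residue characteristics of $Q$. By the Grunwald--Wang theorem such a character exists once $\kappa$ is enlarged, and may be taken unramified above any given finite set of primes different from $p$.
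\item Let $\Sigma$ be a finite set of primes containing $\Sigma_0$ and those below $Q$ or the ramification of $\chi_0$. Let $L_0\supset F(\mu_p)$ be a finite Galois extension of $\Q$ over which $\rb$ and $\chi_0$ are trivial. Let $l\notin\Sigma$ be a prime not dividing $[L_0:\Q]$. Then $\xi$ is a finite order character of the cyclotomic $\Z_l$-extension of $\Q$ which is nontrivial on the decomposition groups at $\Sigma\cup\{l\}$. Any character of large enough order will do.
\item $\chi_1$ has values in $1+Y\Lambda$ and is unramified above $\Sigma$.
\end{itemize}
Put
$$\rb_2=\rb\otimes\bar\chi,\qquad\rb_1=\rb_2^{\,c\vee}\otimes\bar\epsilon^{\,1-2n},\qquad\bar r=\rb_1\oplus\rb_2.$$
There is $z\in G_{L_0(\mu_{p^\infty})}$ with $\xi(z)=\zeta\ne1$. It acts on $\rb_1$ and $\rb_2$ by the scalars $\zeta^{-1}$ and $\zeta$; so $\rb_1\not\simeq\rb_2$, as $l$ is odd. Whenever $\xi(g)\ne1$, the ratio of an eigenvalue of $\rb_1(g)$ to one of $\rb_2(g)$ has order divisible by $l$. Hence $\bar r(\Frob_v)$ has distinct eigenvalues for $v\in Q$. Moreover $\bar r$ is decomposed generic: take any large prime with the same Frobenius class in $L_0$ as $p'$, at which $\xi\ne1$.

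By (c), above $p$ the representations $\rb_1$ and $\rb_2$ are reductions of crystalline representations with $\tau$-weights
\begin{equation}\label{eq:wts}
(h_{\tau,i}+a_\tau+k_\tau)_{i}\qquad\text{and}\qquad(h_{\tau,i}+a_\tau)_{i}.
\end{equation}
These are $2n$ distinct integers in an interval of length $2H-1$. For $\tau\in\Phi$, write their decreasing rearrangement as $(\tilde\lambda_{\tau,i}+2n-i)_{1\le i\le 2n}$. The total number of inversions is $\len(k)$, and $\tilde\lambda_{\tau,1}-\tilde\lambda_{\tau,2n}\le2H-2n$.

\subsection{The Siegel stratum}
Let $\tilde G$ be the quasi-split group $\mathrm U(n,n)$ over $F^+$. Let $P=GU$ be its Siegel parabolic, with $G=\mathrm{Res}_{F/F^+}\GL_n$ given by the lower right block, as in \cite[\S2.2]{ACC}. Let $\Gamma$ be the Sylow $p$-subgroup of $\Lambda^\times$. The local ring $\tilde A=\calo[\Gamma\times\Delta]$ maps to $A\otimes\Lambda$, and the character $\delta\cdot(\chi\circ\det)^{-1}$ of the prime-to-$p$ part of $K$ lifts to $\tilde A^\times$.

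We choose a level $\tilde K$ as follows. Below $v\in Q$ take the parahoric of type $(2n-1,1)$ in $\GL_{2n}(F_v)$. Below $\n$, and below the ramification of $\chi$ away from $p$, take the product of $K$, the integral points of $U$, and a deep principal congruence subgroup. Elsewhere take the integral points of $\tilde G$. Then $\tilde K\cap P=(\tilde K\cap U)\rtimes K$, and our character extends to $\tilde K$, trivially on $U$. This defines a coefficient system $V_{\tilde\lambda}\otimes\tilde A$ on the locally symmetric space $\tilde X$ of level $\tilde K$, which has complex dimension $d$.

Let $\cH$ be the polynomial $\tilde A$-algebra on the Hecke operators of $\tilde G$ at good places. Let $\cH^+=\cH[\tilde U_v:v\in Q]$, where $\tilde U_v$ is the double coset of $\mathrm{diag}(1,\dots,1,\varpi_v^{-1})$. The unnormalized Satake transform, twisted by $\chi$, is a homomorphism $\cS_\chi:\cH^+\to\T_Q^+\otimes\Lambda$. It sends the Hecke polynomial of $\tilde G$ at $v$ to the polynomial with roots
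\begin{equation}\label{eq:sat}
\chi(\Frob_v)\,\alpha\qquad\text{and}\qquad q_v^{2n-1}\chi(\Frob_{v^c})^{-1}\beta^{-1},
\end{equation}
where $\alpha$ and $\beta$ run over the roots of $P_v$ and $P_{v^c}$ \cite[\S2.2]{ACC}. Counting single cosets gives $\cS_\chi(\tilde U_v)=q_v^n\chi(\Frob_v)^{-1}U_v$.

Let $\tilde\m\subset\cH$ be the maximal ideal attached to $\bar r$. Let $\tilde C_c\to\tilde C\to\tilde C_\partial$ be the triangle of compactly supported, ordinary and Borel--Serre boundary cohomology of $V_{\tilde\lambda}\otimes\tilde A$, localized at $\tilde\m$. The next lemma is a variant of \cite[Thm.\,4.2.1]{ACC}; for integral forms of Kostant's theorem compare \cite{PT}.

\begin{lemma}\label{lem:siegel}
Put $D=(C_Q\otimes\Lambda)[-\len(k)]$. There are maps of complexes of $A\otimes\Lambda$-modules
$$D\xrightarrow{\ \mathrm{in}\ }\tilde C_\partial\otimes_{\tilde A}(A\otimes\Lambda)\xrightarrow{\ \mathrm{pr}\ }D$$
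such that, up to homotopy, $\mathrm{pr}\circ\mathrm{in}=1$ and $\mathrm{pr}\circ\theta=\cS_\chi(\theta)\circ\mathrm{pr}$ for $\theta\in\cH^+$.
\end{lemma}

\begin{proof}
For $\tau\in\Phi$, the group $P_\tau$ acts by affine maps on $U_\tau=P_\tau/G_\tau$, an affine space over $\calo$. Let $\Omega_\tau^\bullet$ be the complex of polynomial differential forms on it for which the polynomial degree plus the form degree is less than $p$. By the Poincar\'e lemma this is a $P_\tau$-equivariant resolution of $\calo$. For $w\in V_{\tilde\lambda_\tau}$, the polynomial $u\mapsto uw$ has degree at most $n(2H-2n)<p-n^2$. Hence the $U_\tau$-invariants of $V_{\tilde\lambda_\tau}\otimes\Omega_\tau^\bullet$ form the whole Lie algebra complex $\cK_\tau=\Hom(\wedge^\bullet\mathrm{Lie}\,U_\tau,V_{\tilde\lambda_\tau})$. Taking tensor products over $\Phi$, we obtain equivariant maps
\begin{equation}\label{eq:dR}
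\cK\longrightarrow V_{\tilde\lambda}\otimes\Omega^\bullet\xleftarrow{\ \sim\ }V_{\tilde\lambda}.
\end{equation}
They identify $\cK$ with $R\Gamma(\Gamma_U,V_{\tilde\lambda})$ for any lattice $\Gamma_U\simeq\Z^d$ dense in $U(\calo_{F^+}\otimes\Z_p)$. Indeed, filtering $V_{\tilde\lambda}$ by saturated $U$-stable submodules reduces this to trivial coefficients. There the map is integration of constant forms over subtori, and it is an isomorphism because $\Gamma_U\otimes\calo=\bigoplus_\tau\mathrm{Lie}\,U_\tau$, the prime $p$ being unramified.

In either $\GL_n$-block, two coordinates of a weight of $\cK_\tau$ differ by at most $2H-n$. So all its dominant weights lie in the lowest $p$-alcove. The corresponding Weyl modules are simple modulo $\wp$, and there are no extensions between them \cite[II.2.14, II.5.6]{Ja}. Thus $\cK$ is the direct sum of its $G$-isotypic subcomplexes. By Kostant's theorem \cite[\S5]{Ko} and \eqref{eq:wts}, the representation $V_{\lambda+a}$ occurs exactly once in the terms of $\cK$, in degree $\len(k)$. So $V_{\lambda+a}[-\len(k)]$ is a direct summand of $\cK$.

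The locally symmetric space $X^P$ of level $\tilde K\cap P$ is open in the boundary $\partial\tilde X$, and fibres over $X_K$ in compact tori. Tensor all coefficients with $A\otimes\Lambda$, on which the level acts by the character above. By the Leray spectral sequence, pull-back followed by \eqref{eq:dR} is an isomorphism $R\Gamma(X_K,\cK)\simeq R\Gamma(X^P,V_{\tilde\lambda})$, with or without compact supports. Multiplication by $\chi\circ\det$ identifies $R\Gamma(X_K,V_\lambda\otimes A)\otimes\Lambda$ with the cohomology of $V_{\lambda+a}$. Using (a), we find that $D$ is a direct summand of both ends of
$$R\Gamma_c(X^P,V_{\tilde\lambda})\longrightarrow R\Gamma(\partial\tilde X,V_{\tilde\lambda})\longrightarrow R\Gamma(X^P,V_{\tilde\lambda}),$$
and that the composite is the identity on $D$. This gives $\mathrm{in}$ and $\mathrm{pr}$. The single cosets of each generator of $\cH^+$ have representatives in $P$, and these act on pulled-back cochains through their images in $G$. This is the equivariance of $\mathrm{pr}$. It implies that $\mathrm{pr}$ factors through the localization at $\tilde\m$.
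\end{proof}

We have $F^+\ne\Q$, and $\bar r$ is decomposed generic of length two. Under these conditions \cite[Thm.\,1.1]{CS} says that, at $\tilde\m$, mod $p$ cohomology vanishes in degrees $<d$ and compactly supported mod $p$ cohomology vanishes in degrees $>d$. So the minimal complexes $\tilde C_c$ and $\tilde C$ lie in degrees $\le d$ and $\ge d$ respectively. Let $H_!$ be the image of $H^d(\tilde C_c)\to H^d(\tilde C)$. It is a submodule of $\tilde C^d$, hence free over $\calo$.

\begin{proposition}\label{prop:key}
If $\theta\in\cH^+$ kills $H_!$, then $\cS_\chi(\theta)\in J_{d-\len(k)}(C_Q\otimes\Lambda)$.
\end{proposition}

\begin{proof}
Represent $\tilde C_\partial$ by the cone
$$\cdots\to\tilde C_c^{d-1}\to\tilde C_c^d\to\tilde C^d\to\tilde C^{d+1}\to\cdots,$$
with $\tilde C^d$ in degree $d$. The middle arrow has image $H_!$. So a chain endomorphism of $\tilde C$ representing $\theta$, extended by zero in degrees $<d$, is a chain endomorphism $\theta'$ of the cone. By Lemma \ref{lem:siegel}, the map $\cS_\chi(\theta)\,\mathrm{pr}-\mathrm{pr}\,\theta'$ is null-homotopic on the subcomplex given by $\tilde C$. Extending the homotopy by zero, we see that it is homotopic to a chain map $\psi$ which vanishes in degrees $\ge d$. Therefore $\cS_\chi(\theta)$ is homotopic to $\psi\,\mathrm{in}+\mathrm{pr}\,\theta'\,\mathrm{in}$, which lies in $J_d(D)$.
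\end{proof}

\subsection{Galois representations of the cusp forms}\label{sec:cusp}
Suppose that $H_!\ne0$, and let $\tilde\T$ be the image of $\cH$ in $\End(H_!)$. To a cuspidal representation $\Pi$ of $\tilde G$ of weight $\tilde\lambda$, \cite[Thm.\,2.3.3]{ACC} attaches, by base change, a semisimple $2n$-dimensional representation $r$ of $G_F$. It is de Rham with the weights \eqref{eq:wts}. It is unramified above a prime $\ne p$ at which $F$ and $\Pi$ are unramified. It satisfies local--global compatibility above every prime split in $F_0$, including $p$; so in our situation it is crystalline.

\begin{lemma}\label{lem:irr}
The ring $\tilde\T$ is reduced. Each of its $\overline\Q_p$-points comes from a cuspidal $\Pi$, and the associated $r$ is irreducible.
\end{lemma}

\begin{proof}
Inner cohomology is a subquotient of the cohomology of the discrete spectrum. So $\tilde\T$ is reduced, and its points come from discrete, hence unitary, representations $\Pi$. Let $v$ be a good place above a prime at which $\bar r$ is decomposed generic. No two Satake parameters of $\Pi_v$ have ratio $q_v$, so $\Pi_v$ is generic. By Jacquet--Shalika \cite[Cor.\,2.5]{JS}, the absolute values of its Satake parameters lie strictly between $q_v^{-1/2}$ and $q_v^{1/2}$.

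Suppose that $\Pi$ is not cuspidal. By Langlands' criterion for square-integrability, its cuspidal support has a factor $\sigma|\det|^s$, with $\sigma$ unitary cuspidal on some $\GL_m(\A_F)$ and $s\ne0$ real. The infinitesimal character of this factor has entries in $\frac12+\Z$, so $2s\in\Z$ by \cite[Lemme 4.9]{Cl}. A product of $m$ Satake parameters then has absolute value $q_v^{-ms}$, contradicting the bound.

If $r$ is reducible, it has a summand $r_2$ lifting $\rb_2$. By Fontaine--Laffaille theory the $\tau$-weights of $r_2$ are the $h_{\tau,i}+a_\tau$. So $\det r_2$ comes from an algebraic Hecke character of weight $n(2n-1-k_\tau)$, for any $\tau$. A product of $n$ Satake parameters then has absolute value $q_v^{-nk_\tau/2}$. As $k_\tau$ is a nonzero integer, this again contradicts the bound.
\end{proof}

Fix a complex conjugation $c\in G_{F^+}$. Since $r$ is irreducible, the base change of $\Pi$ is cuspidal and conjugate self-dual. The sign theorem \cite[Thm.\,1.2]{BC2} then gives a nondegenerate \emph{symmetric} form with $\langle r(g)x,r(cgc)y\rangle=\epsilon^{1-2n}(g)\langle x,y\rangle$.

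Let $\cA$ be the $\tilde\T$-algebra generated by the image of $G_F$ under the product of all the $r$. Its trace takes values in $\tilde\T$, by Chebotarev's theorem. Taking adjoints is an anti-involution of $\cA$ which interchanges $\rb_1$ and $\rb_2$. By \cite[Thm.\,1.4.4, Lemma 1.8.2]{BC1}, $\cA$ is a generalized matrix algebra whose two idempotents can be chosen adjoint to each other. Their images in each $r$ are complementary isotropic subspaces. Taking dual bases in them, we get
\begin{equation}\label{eq:gma}
\cA=\begin{pmatrix}M_n(\tilde\T)&M_n(B_{12})\\M_n(B_{21})&M_n(\tilde\T)\end{pmatrix},\qquad r(cgc)=\epsilon^{1-2n}(g)\,W\,{}^tr(g)^{-1}W,\quad W=\begin{pmatrix}0&1_n\\1_n&0\end{pmatrix}.
\end{equation}
The $\tilde\T$-modules $B_{12}$ and $B_{21}$ are finitely generated. They are \emph{faithful}, because $\tilde\T$ is reduced and every $r$ is irreducible. We will use two facts.
\begin{itemize}
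\item[(d)] Suppose that, under a local homomorphism from $\tilde\T$ to an artinian ring, the trace becomes a sum $\cT_1+\cT_2$ of pseudocharacters lifting $\tr\rb_1$ and $\tr\rb_2$. Then $B_{12}B_{21}$ maps to zero, and the diagonal blocks become representations of $\cA$ with traces $\cT_1$ and $\cT_2$ \cite[Prop.\,1.5.1]{BC1}.
\item[(e)] A finite $\cA$-module is a quotient of some $\cA^m$. So it is unramified wherever all the $r$ are, and it is a quotient of a lattice in a crystalline representation whose weights are among \eqref{eq:wts}.
\end{itemize}

\subsection{A splitting property}
The proof of the next proposition is deferred to \S\ref{sec:split}.

\begin{proposition}\label{prop:split}
For all $N$ and $Q$, the differential of the minimal complex $C_Q$ vanishes on $C_Q^{b-1}$ and on $C_Q^t$.
\end{proposition}

Taking $Q$ empty and $N$ arbitrary, we see that the same holds for $C$.

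\section{\bf Patching and congruences}

\subsection{Galois representations over the Hecke algebra}
For $v\mid p$, fix a crystalline character $\psi_v$ with $\tau$-weights $h_{\tau,n}-H$. Let $R_Q$ be the universal ring for deformations $\rho$ of $\rb$ which are unramified outside $\Sigma_0$ and $Q$ and satisfy the following conditions. For $v\mid p$, the twist $\rho\otimes\psi_v^{-1}$ is Fontaine--Laffaille with weights in $[0,p-2]$. For $v\in Q$, the restriction of $\rho$ is a sum of characters, of which only the one belonging to $\alpha_v$ may ramify.

\begin{proposition}\label{prop:gal}
For $j\in\cL$, the ring $\T_Q/(\T_Q\cap J_j(C_Q))$ is a quotient of $R_Q$.
\end{proposition}

\begin{proof}
Call this ring $B$, and let $B^+\supset B$ be the corresponding quotient of $\T_Q^+$. We may assume $B\ne0$. Choose $k$ with $j=d-\len(k)$, and take $e=1$, so that $\chi=\chi_0\xi$. By Prop.\,\ref{prop:key}, the map $\cS_\chi:\cH^+\to B^+$ factors through the action on $H_!$. So the trace of $\cA$ gives a pseudocharacter $\cT_\chi:G_F\to B$. By \eqref{eq:sat}, at good places
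$$\cT_\chi(\Frob_v)=\chi(\Frob_v)\,T_{v,1}+\chi(\Frob_{v^c})^{-1}\,T'_v,$$
with $T'_v$ independent of $\chi$. As in \cite{HLTT, Sc}, we separate the two terms by varying $\chi$.

On the open set where $\xi\ne1$, consider the locally constant function
$$s_\xi=\frac{\xi\,\cT_{\chi_0\xi}-\xi^{-1}\cT_{\chi_0\xi^{-1}}}{\chi_0\,(\xi^2-\xi^{-2})}.$$
It takes the value $T_{v,1}$ at the good Frobenius elements in this set. Let $\xi'$ belong to a second prime $l'$. By Chebotarev's theorem, $s_\xi=s_{\xi'}$ where both are defined. Let $I$ and $I'$ be the closed normal subgroups of $G_F$ generated by inertia above $l$ and $l'$. Given $g$, choose $\sigma\in I$ and $\sigma'\in I'$ with $\xi(g\sigma)\ne1$ and $\xi'(g\sigma')\ne1$, and put
$$\cT(g)=s_\xi(g\sigma\sigma')=s_{\xi'}(g\sigma\sigma').$$
The first expression does not depend on $\sigma'$ or $\xi'$, and the second does not depend on $\sigma$. So $\cT$ is a well-defined locally constant function on $G_F$ which extends every $s_{\xi'}$. Hence $\cT(\Frob_v)=T_{v,1}$ for almost all good $v$. It follows that there is a locally constant $\cT'$ such that $\cT_\chi=\chi\cT+(\chi^c)^{-1}\cT'$ for \emph{every} $\chi$.

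Now enlarge $L_0$ so that $\cT$ and $\cT'$ factor through $\Gal(L_0/F)$, and choose $\xi$ accordingly. Then $\cT_\chi$ factors through the product of $\Gal(L_0/F)$ and the image of $\xi$. Its two summands are cut out by central idempotents coming from the second factor, so they are pseudocharacters. Hence so are $\cT$ and $\cT'$. By (d), for every $\chi$ the diagonal blocks of \eqref{eq:gma} give representations $\rho_1,\rho_2$ over $B$. The representation $\rho=\rho_2\otimes\chi^{-1}$ has trace $\cT$, so it is independent of $\chi$ up to isomorphism.

We check the local conditions. The condition at $p$ follows from (e): after twisting by $\psi_v^{-1}$ and by a crystalline lift of $\chi^{-1}$, the weights \eqref{eq:wts} lie in $[0,3H-1]$. Let $w$ be a place not above $\Sigma_0$ and not in $Q\cup Q^c$. Choosing $\chi$ unramified above its residue characteristic, we see from (e) that $\rho$ is unramified at $w$.

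Let $v\in Q$, let $\sigma$ lie in the inertia group, and let $\varphi$ be a Frobenius lift corresponding to $\varpi_v$. Since $q_v\equiv1$ and $\bar r(\varphi)$ has distinct eigenvalues, each $\Pi_v$ is an irreducible principal series, and at most one of its characters $\eta$ is ramified. If none is, then $r(\sigma)=1$. Otherwise the vectors of our level form a line, on which $\tilde U_v$ acts by $q_v^{(2n-1)/2}\eta(\varpi_v)^{-1}$, while $\varphi$ acts on the ramified line of $r$ by $q_v^{(2n-1)/2}\eta(\varpi_v)$. In both cases, for all $g\in G_F$, the operator
$$\tr\bigl(r(g)\,(r(\sigma)-1)\,(\tilde U_v\,r(\varphi)-q_v^{2n-1})\bigr)$$
is zero. So it kills $H_!$, and maps to zero in $B^+$. The elements $(\rho_1(g),\rho_2(g))$ span $M_n(B)\times M_n(B)$, and therefore
$$(\rho_i(\sigma)-1)\bigl(\cS_\chi(\tilde U_v)\rho_i(\varphi)-q_v^{2n-1}\bigr)=0\qquad(i=1,2).$$
For $i=1$ the second factor is invertible. So $\rho_1$ is unramified at $v$, and by \eqref{eq:gma} $\rho$ is unramified at $v^c$. For $i=2$ we get $(\rho(\sigma)-1)(U_v\rho(\varphi)-q_v^{n-1})=0$. Any lift of $\rb$ at $v$ is a sum of characters, and this relation shows that those not belonging to $\alpha_v$ are unramified.

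We thus have a map $R_Q\to B$. Given a good $v$, choose $\chi$ for which $v$ remains good and $\xi(\Frob_v)\ne1$. The two groups of roots in \eqref{eq:sat} are then residually disjoint. By Hensel's lemma $\rho(\Frob_v)$ has characteristic polynomial $P_v$. So the map is surjective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}\label{sec:patch}
Let $q=\dim H^1(G_{F,\Sigma_0},\ad\,\rb(1))$. For each $N$ there is a set $Q_N$ of $q$ auxiliary places such that the map
\begin{equation}\label{eq:TW}
H^1(G_{F,\Sigma_0},\ad\,\rb(1))\longrightarrow\kappa^{Q_N},
\end{equation}
given by the diagonal entries of the $x(\Frob_v)$ belonging to the $\alpha_v$, is injective. This is the usual argument \cite[\S6.2]{ACC}. The scalar element in (H2) shows that a class $x\ne0$ stays nonzero over the field $F'$ cut out by $\ad\,\rb$ and $\mu_{p^N}$. As the image is enormous, some $g\in G_{F(\mu_{p^N})}$ with $\rb(g)$ regular semisimple fixes a nonzero vector in the span of $x(G_{F'})$. After $g$ is multiplied by an element of $G_{F'}$, the matrix $x(g)$ has a nonzero diagonal entry in an eigenbasis of $\rb(g)$. Chebotarev's theorem now gives a place which detects $x$, and we repeat.

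The dual Selmer group for $R_{Q_N}$ lies in the kernel of \eqref{eq:TW}, so it is zero. In the Greenberg--Wiles formula the global invariants contribute $1$, the places above $p$ contribute $2b$ \cite[\S2.4.1]{CHT}, and the infinite places contribute $-d$. Each place of $Q_N$ contributes $1$, and the other places contribute $0$, by (H4). Hence $R_{Q_N}$ is a quotient of
$$R_\infty=\calo[[x_1,\dots,x_s]],\qquad s=q+1+2b-d=q-(t-b).$$
Applying \eqref{eq:TW} to the scalar classes given by Kummer theory, we also see that $\calo_F^\times/(\calo_F^\times)^p$ injects into $\Delta/\Delta^p$.

By Prop.\,\ref{prop:split}, the terms of $C_{Q_N}$ in degrees $[b,t]$ form a direct summand $D_N$, and those of $C$ form a direct summand $D_0$. The ring $\T_{Q_N}$ acts on $D_N$, and $J_j(C_{Q_N})$ maps into $J_j(D_N)$. We regard $D_N$ as a complex over a quotient of $S_\infty=\calo[[\Z_p^q]]$, and patch as in \cite[\S6]{CG}. The data to be patched are $D_N$, the image of $\T_{Q_N}$ in $\End(D_N)$, the isomorphism of Lemma \ref{lem:aux}(1), the map $\calo_F^\times\to\Delta$, and, for each $j\in\cL$, the image of $\T_{Q_N}\cap J_j(C_{Q_N})$ together with $s$ generators of the quotient by it (Prop.\,\ref{prop:gal}). The ranks of the $D_N$ are those of $D_0$. So modulo an open ideal of $S_\infty$ these data fall into finitely many isomorphism classes. A diagonal argument gives a complex $D_\infty$ of finite free $S_\infty$-modules in degrees $[b,t]$, and a commutative local $S_\infty$-subalgebra $\T_\infty\subset\End(D_\infty)$, with the following properties.
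\begin{itemize}
\item[(i)] $D_\infty\otimes_{S_\infty}\calo\simeq D_0$, and the image of $\T_\infty$ in $\End(H^t(C)[1/p])$ is $\T$.
\item[(ii)] For $j\in\cL$, the ring $\T_\infty/(\T_\infty\cap J_j(D_\infty))$ is a quotient of $R_\infty$.
\item[(iii)] A closed subgroup of $\Z_p^q$ of rank $f-1$ acts trivially on $H^*(D_\infty)$.
\end{itemize}
Here $\T_\infty$ contains the image of $S_\infty$ by Lemma \ref{lem:aux}(2). In (ii) we use that membership in $J_j$ passes to the limit, by compactness. Property (iii) follows from Lemma \ref{lem:aux}(3) and the injectivity on units noted above.

Let $\gamma$ be the codimension of the support of $H^*(D_\infty)$ in $\mathrm{Spec}\,S_\infty$. By (iii), $\gamma\ge f-1$. For $i\in[b,t]$, Lemma \ref{lem:len} gives $j\in\cL$ with $j\le i<j+\gamma$. By Lemma \ref{lem:J}(2) and (ii), the ring $\T_\infty$ acts on $H^i(D_\infty)$ through a quotient of $R_\infty$. As $\T_\infty$ is finite over $S_\infty$, the dimension and depth of this module are the same over $S_\infty$, $\T_\infty$ and $R_\infty$. In particular its dimension is at most $s+1$. Since $i$ was arbitrary, $\gamma\ge t-b$.

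By the acyclicity lemma \cite[Lemma 6.2]{CG}, $D_\infty$ is a free resolution of $M_\infty=H^t(D_\infty)$. So $M_\infty$ has depth at least $q+1-(t-b)=\dim R_\infty$. By the Auslander--Buchsbaum formula it is free over $R_\infty$, and $R_\infty$ is the image of $\T_\infty$ in $\End(M_\infty)$. As $S_\infty$ acts through this image, $H^t(C)=M_\infty\otimes_{S_\infty}\calo$ is free over a quotient of $\T_\infty$. By (i), its torsion-free quotient is free over $\T$. The rank is one, by (b). \qed

\subsection{The main theorem on congruences}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses hold for $\tilde\pi$ as well as for $\pi$. By Theorem \ref{thm:free} for $\tilde\pi$, the right-hand side of \eqref{eq:pair} is $\calo/\eta_{\tilde\pi}$. The substitution $T_{v,i}\mapsto T_{v,n-i}T_{v,n}^{-1}$, which corresponds to taking contragredients, identifies the Hecke algebras of $\pi$ and $\tilde\pi$ together with their characters. So $\eta_{\tilde\pi}=\eta_\pi$, and this ideal is generated by $\Lalg(1,\Ad^0,\pi)$.

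The ideal $\eta_\pi$ consists of the values at $\pi$ of those elements of $\T$ which vanish at every other $\pi'$. Each such value is divisible by $\wp^{m(\pi,\pi')}$, which gives the lower bound. For each other $\pi'$ occurring in $\T$, choose an element $T_{v,i}-\phi_{\pi'}(T_{v,i})$ whose value at $\pi$ has valuation $m(\pi,\pi')$. The product of these elements gives the upper bound.
\end{proof}

\section{\bf The splitting property}\label{sec:split}

We now prove Prop.\,\ref{prop:split}. By Lemma \ref{lem:J}(1), it suffices to show that $1\in J_j(C_Q)$ for $j=t+1$ and $j=b$. Choose a shift $k$ of length $b$, taking all $k_\tau=1$ if $\lambda$ is regular. We treat $j=t+1=d-\len(k)$, using the block $B_{12}$. The proof for $j=b$ is the same, with $-k$ in place of $k$ and the indices $1,2$ interchanged. Fix $\chi_0$ and $\xi$ as in \S\ref{sec:twist}. The integer $e$ and the character $\chi_1$ will be chosen later.

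\subsection{An Asai Selmer group}
Let $M=\Hom(\rb_2,\rb_1)$, viewed as the upper right block of matrices, with $\rb_1(g)=\bar\epsilon^{\,1-2n}(g)\,{}^t\rb_2(cgc)^{-1}$. Extend it to a $G_{F^+}$-module by letting $c$ act as $X\mapsto-{}^tX$. Any other complex conjugation $gc$ acts by the same formula in the coordinate $X\rb_2(g)$. So its invariants have dimension $n(n-1)/2$.

The twist $M\otimes\xi^2$ is trivial over $L_0$, whose degree is prime to $l$. So at a finite place where $\xi$ is nontrivial, both $M$ and $M^*=M^\vee(1)$ have no local invariants. If the place is prime to $p$, their local $H^1$ vanishes too. This applies above $\Sigma\cup\{l\}$.

Above $p$, the module $M$ is Fontaine--Laffaille with weights $h_{\tau,i'}+k_\tau-h_{\tau,i}$. They lie in $[1-2H,2H-1]$, an interval of length less than $p-1$. We impose the local condition that the extension of $\kappa$ by $M$ be Fontaine--Laffaille in this interval. Its dimension is the number of negative weights; see \cite[\S2.4.1]{CHT}. The sum of these dimensions over the places of $F^+$ above $p$ is $\len(k)=b$. At the other finite places we impose the unramified condition. Let $\Sel(M)\subset H^1(F^+,M)$ be the resulting Selmer group, and $\Sel(M^*)$ the dual Selmer group. For a set $R$ of places, let $\Sel^R(M)$ be obtained by dropping the conditions at $R$.

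\begin{lemma}\label{lem:euler}
$M$ is a sum of pairwise non-isomorphic absolutely irreducible modules $M_i$, and $\dim\Sel(M_i)=\dim\Sel(M_i^*)$ for each $i$.
\end{lemma}

\begin{proof}
By the Greenberg--Wiles formula, the difference of the dimensions is the number of negative weights of $M_i$ minus $\sum_{v\mid\infty}\dim H^0(F_v^+,M_i)$. In the first case of (H3), $M$ is absolutely irreducible and the difference is $b-b=0$. In the second case $M=M_0\oplus M_1$, where $M_1$ is a twist of $\ad^0\rb$ and the line $M_0$ is spanned by the polarization of $\rb_2$. This polarization is symmetric for every complex conjugation, by \cite[Thm.\,1.2]{BC2} applied to a twist of $\pi$. So complex conjugations act on $M_0$ by $-1$. The weights of $M_0$ are $k_\tau=1$. The differences are thus $0-0$ and $b-b$.
\end{proof}

\begin{lemma}\label{lem:sel}
There is an integer $c_0\ge1$ with the following property. For every $e\ge2$ there are a finite set $R$ of degree one places of $F^+$, split in $F$ and not above $\Sigma\cup\{l\}$, and a character $\chi_1:G_{F^+}\to1+Y\Lambda$ unramified outside $R$, such that
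\begin{enumerate}
\item $\dim\Sel^R(M)\le c_0$;
\item if $\chi_1\equiv1+Y\nu\pmod{\wp,Y^2}$, then $x\mapsto\nu\cup x$ is injective from $\Sel^R(M)$ to $H^2(F^+,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p^m$ kill $1+Y\Lambda$, and let $L_1$ be the extension of $L_0(\mu_{p^m})$ cut out by $\xi$. The element $z$ of \S\ref{sec:twist} is central in $\Gal(L_1/F^+)$. It acts on $M$ and $M^*$ by scalars $\omega$ and $\omega^{-1}$, with $\omega^2\ne1$. So restriction to $G_{L_1}$ is injective on $H^1(F^+,M)$ and on $H^1(F^+,M^*)$.

For $g\in G_{L_1}$, define a bilinear form on $\Sel(M)\times\Sel(M^*)$ by $\beta_g(x,y)=\langle x(g),y(g)\rangle$. The span of these forms contains
$$\beta_{gg'}-\beta_g-\beta_{g'}=\langle x(g),y(g')\rangle+\langle x(g'),y(g)\rangle.$$
Replacing $g$ by $zgz^{-1}$ multiplies the two terms by $\omega$ and $\omega^{-1}$. So the span contains each of them. The maps $x\mapsto x(g)$ span a Galois submodule of $\bigoplus_i\Hom(\Sel(M_i),M_i)$ and have no common kernel. As the $M_i$ are distinct and absolutely irreducible, they span all of it. The same holds for $M^*$. Hence the span of the $\beta_g$ contains every direct sum of forms on the spaces $\Sel(M_i)\times\Sel(M_i^*)$. By Lemma \ref{lem:euler} it contains a nondegenerate form $\beta$, which is a combination of at most $(\dim\Sel(M))^2$ of the $\beta_g$.

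By Chebotarev's theorem we can therefore write $\beta=\sum_{\q\in R_1}u_\q\beta_{\varphi_\q}$ with $u_\q\in\kappa$. Here $R_1$ is a set of at most $(\dim\Sel(M))^2$ degree one places, completely split in $L_1$ and not above $\Sigma\cup\{l\}$, and $\varphi_\q$ is a Frobenius lift. Thus $\dim\Sel^{R_1}(M)\le\dim\Sel(M)+n^2|R_1|$ is bounded independently of $e$. Choose generators $\sigma_\q$ of tame inertia so that the local Tate pairing of $x$ with an unramified class $y$ is $\langle x(\sigma_\q),y(\varphi_\q)\rangle$.

We claim that for all but finitely many $w\in\bar\kappa$, the equations
\begin{equation}\label{eq:trans}
x(\sigma_\q)=w\,u_\q\,x(\varphi_\q)\qquad(\q\in R_1)
\end{equation}
have no nonzero solution in $\Sel^{R_1}(M)\otimes\bar\kappa$. Otherwise they have a polynomial solution $x_0+wx_1+\cdots$ with $x_0\ne0$. The constant term gives $x_0\in\Sel(M)$, and the linear term gives $x_1(\sigma_\q)=u_\q x_0(\varphi_\q)$. For $y\in\Sel(M^*)$, global reciprocity for $x_1\cup y$ reads $\beta(x_0,y)=0$. This contradicts the nondegeneracy of $\beta$. Enlarge $\kappa$ so that it contains such a $w$.

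It remains to construct $\chi_1$. Let $S$ be a finite set of places of $F^+$ with trivial $S$-class group, containing $R_1$, the infinite places and those above $\Sigma\cup\{l\}$. An $S$-unit which is not a $p^m$-th power does not become one in $F(\mu_{p^m})$, as $p$ is odd, and its Kummer extension has degree prime to $l$. So there is a degree one place outside $S$, split in $F(\mu_{p^m})$, at which it is not a $p^m$-th power and $\xi$ is nontrivial. Choose a finite set $R_2$ of such places so that the $S$-units modulo $p^m$-th powers inject into the local units at $R_2$ modulo $p^m$-th powers. The ring $\Z/p^m$ is self-injective. So, by class field theory, any local characters at $R_1$ with values in $\Z/p^m$ are the restrictions of a character $G_{F^+}\to\Z/p^m$ unramified outside $R=R_1\cup R_2$.

Choose such a character $\nu_0$ with $\nu_0(\varphi_\q)=1$ and $\nu_0(\sigma_\q)=0$ for all $\q\in R_1$. For each $\q\in R_1$ choose $\nu_\q$, trivial at the other places of $R_1$, with $\nu_\q(\varphi_\q)=0$ and $\nu_\q(\sigma_\q)=1$. With brackets denoting lifts to $\calo$, put
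$$\chi_1=(1+Y)^{\nu_0}\prod_{\q\in R_1}(1+[wu_\q]Y)^{\nu_\q}.$$
The local $H^1$ vanishes at $R_2$, so $\Sel^R(M)=\Sel^{R_1}(M)$. This gives (1). At $\q\in R_1$, the cup product $\nu\cup x$ vanishes exactly when $\nu(\varphi_\q)x(\sigma_\q)=\nu(\sigma_\q)x(\varphi_\q)$. This is \eqref{eq:trans}, and (2) follows.
\end{proof}

\subsection{Proof of Prop.\,\ref{prop:split}}
Let $\m_Q$ be the maximal ideal of $\T_Q$, and choose $c_1\geq1$ with $\m_Q^{c_1}=0$. Take $e>c_0c_1$, and let $\chi=\chi_0\xi\chi_1$ with $\chi_1$ as in Lemma \ref{lem:sel}. Under
$$\cH\xrightarrow{\ \cS_\chi\ }\T_Q\otimes\Lambda\longrightarrow\kappa[Y]/(Y^e),$$
the annihilator of $H_!$ generates an ideal $(Y^m)$, with $0\le m\le e$. We claim that $m\le c_0$.

We may suppose $m>0$. There is then a homomorphism $\tilde\T\to\kappa[Y]/(Y^m)$, under which, by \eqref{eq:sat}, the trace of $\cA$ becomes $\chi_1^{-1}\tr\rb_1+\chi_1\tr\rb_2$. Put $B=B_{12}\otimes_{\tilde\T}\kappa[Y]/(Y^m)$. Let $\phi:B\to\kappa[Y]/(Y^i)$ be $\kappa[Y]$-linear, with $i\le m$. By (d), applying $\phi$ to the upper right block of \eqref{eq:gma} and discarding the lower left block gives a representation $r_\phi$ of $\cA$. It is an extension of $\rb_2\otimes\chi_1$ by $\rb_1\otimes\chi_1^{-1}$ over $\kappa[Y]/(Y^i)$.

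Take $i=1$ and write $r_\phi=(1+x_\phi)\bar r$, with $x_\phi:G_F\to M$ a cocycle. If $\phi\ne0$, the image of $\cA$ contains the whole upper right block and is not semisimple, so $x_\phi$ is not a coboundary. By \eqref{eq:gma} we have $x_\phi(cgc)=-{}^tx_\phi(g)$. So $x_\phi$ extends to a cocycle of $G_{F^+}$ vanishing at $c$. By (e), it is unramified outside $\Sigma$, $l$ and $R$. The associated extension of $\kappa$ by $M$ is a subquotient of $r_\phi\otimes r_\phi^\vee$, so by (e) it satisfies our condition at $p$. Thus $\phi\mapsto x_\phi$ is an injection into $\Sel^R(M)$, and $\dim B/YB\le c_0$.

Suppose that $YB\ne0$. Then there is a surjection $B\to\kappa[Y]/(Y^2)$. The resulting cocycle with values in $M\otimes\chi_1^{-2}$ lifts a nonzero class $x\in\Sel^R(M)$ modulo $Y^2$. The obstruction to such a lift is $\pm2\,\nu\cup x\in H^2(F,M)$. As $H^2(F^+,M)$ injects into $H^2(F,M)$, this contradicts Lemma \ref{lem:sel}(2). So $B\simeq\kappa^u$ with $u\le c_0$, and its Fitting ideal is $(Y^u)$. On the other hand, $B_{12}$ is faithful, so its Fitting ideal is zero, and Fitting ideals commute with base change. Hence $m\le u\le c_0$, as claimed.

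By the claim and Prop.\,\ref{prop:key}, some $\theta\in\T_Q\otimes\Lambda$ which lies in $J_{t+1}(C_Q\otimes\Lambda)$ is congruent to $Y^{c_0}$ modulo $\m_Q\otimes\Lambda$. Then $(Y^{c_0}-\theta)^{c_1}=0$, so $Y^{c_0c_1}\in J_{t+1}(C_Q\otimes\Lambda)$. As a complex of $A$-modules, $C_Q\otimes\Lambda=\bigoplus_{i<e}C_QY^i$. Compose multiplication by $Y^{c_0c_1}$ with the inclusion of the summand $i=0$ and the projection onto the summand $i=c_0c_1$. The result is the identity of $C_Q$, which therefore lies in $J_{t+1}(C_Q)$. \qed

\begin{thebibliography}{99}\small
\bibitem{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
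\bibitem{BR} B.~Balasubramanyam, A.~Raghuram, \emph{Special values of adjoint $L$-functions and congruences for automorphic forms on $\GL(n)$ over a number field}, Amer. J. Math. 139 (2017).
\bibitem{BC1} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{BC2} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem{CN} A.~Caraiani, J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem{Cl} L.~Clozel, \emph{Motifs et formes automorphes}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
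\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Di} F.~Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).
\bibitem{Dm} M.~Dimitrov, \emph{On Ihara's lemma for Hilbert modular varieties}, Compos. Math. 145 (2009).
\bibitem{Fo} H.~L.~Fong, \emph{Adjoint $L$-functions, congruence ideals, and Selmer groups over $\GL_n$}, arXiv:2409.14933.
\bibitem{Gh} S.~Gholami, \emph{Non-Eisenstein cohomology of locally symmetric spaces for $\GL_2$ over a CM field}, arXiv:2203.13747.
\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor, J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem{H1} H.~Hida, \emph{Congruences of cusp forms and special values of their zeta functions}, Invent. Math. 63 (1981).
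\bibitem{H2} H.~Hida, \emph{On congruence divisors of cusp forms as factors of the special values of their zeta functions}, Invent. Math. 64 (1981).
\bibitem{JS} H.~Jacquet, J.~Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{KT} C.~Khare, J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem{Ko} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).
\bibitem{MR} B.~Mazur, K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem{NT} J.~Newton, J.~Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem{PT} P.~Polo, J.~Tilouine, \emph{Bernstein--Gelfand--Gelfand complexes and cohomology of nilpotent groups over $\Z_{(p)}$ for representations with $p$-small weights}, Ast\'erisque 280 (2002).
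\bibitem{R1} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem{R2} K.~Ribet, \emph{Mod $p$ Hecke operators and congruences between modular forms}, Invent. Math. 71 (1983).
\bibitem{Sc} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{TU} J.~Tilouine, E.~Urban, \emph{On the cohomology of $\GL(N)$ and adjoint Selmer groups}, arXiv:2101.07740.
\bibitem{Va} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).
\bibitem{Wi} A.~Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990).
\end{thebibliography}
\end{document}
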